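\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\lr}[1]{\langle #1\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\inn}{in}

\begin{document}

\title[Quantization of spherical varieties]
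{$U_q(\g)$ invariant Quantization of Spherical Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group and $q$ a nonzero complex number which
is not a root of unity. We classify the quantum spherical varieties of $G$,
that is, the multiplicity free $U_q(\g)$ module algebras without zero divisors.
Each of them lies in a unique maximal one with the same weight lattice.
The maximal ones correspond to explicit data: a lattice, a bicharacter on it,
a partial isometry of the Dynkin diagram, and at most two scalars for each
simple root. This is a quantum counterpart of Luna's classification.
We also determine the subalgebras cut out by polyhedral cones.
As applications, we find all such quantizations of the minimal nilpotent orbits
and characterize the non-Hermitian quantum symmetric spaces of Letzter by their
multiplicities.
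\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected complex reductive group with Lie algebra $\g$, and $M$ a
quasi-affine $G$-variety. An invariant quantization of $M$ is an algebra with a
$U_q(\g)$ invariant product and the same multiplicities as $\C[M]$.
When $M$ is a semisimple coadjoint orbit and the deformation parameter is formal,
Donin \cite{Do} found all invariant deformation quantizations. They correspond to
formal paths in an explicit variety of brackets. His result suggests two problems.

1) What are the invariant quantizations when $q$ is a complex number?
In this case there is no bracket to start from, and the algebra need not belong
to a family with a commutative member.

2) What happens for other varieties, such as nilpotent orbits and
symmetric spaces?

For $SU_q(2)$ these problems were treated by Podle\'s \cite{Po} and by De Commer
and Yamashita \cite{DY}. Hoshino \cite{Ho} solved the first problem for the
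semisimple orbits of $SL_n$, assuming that the equivariant modules form a
semisimple category with the classical fusion rules. Quantum symmetric spaces
were constructed in all types by Letzter \cite{Le}, see also \cite{Ko}, and the
construction was extended to generalized Satake diagrams by Regelskis and Vlaar
\cite{RV}. Their rigidity is known among the coideals with a prescribed classical
limit \cite{Le}, and for a formal parameter \cite{DNTY}.

In this paper we solve both problems for spherical varieties, for every $G$ and
every $q$ which is not a root of unity. We call a $U_q(\g)$ module algebra
{\em spherical} if it is multiplicity free and has no zero divisors. We assume
nothing about a classical limit, an embedding into $\C_q[G]$, or the category of
modules. The commutative prototype of our problem is the classification of
spherical homogeneous spaces, proposed by Luna \cite{Lu} and established in
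\cite{Lo}, \cite{BP}, together with the theory of their embeddings \cite{LV}.

The answer is as follows. The highest weights of a spherical algebra $A$ generate
a lattice $\Xi$, and the highest weight vectors commute up to a bicharacter
$\omega$ of $\Xi$. We attach to $A$ a partial isometry $\tau$ of the Dynkin
diagram and scalars $c_i,s_i$. The algebra is determined by its highest weights
and the datum
$$\DD=(\Xi,\omega,\tau,c,s).$$
A datum occurs if and only if it satisfies the four explicit conditions of
Definition \ref{adm}. For each such datum there is a largest algebra, $A(\DD)$,
whose highest weights are given by a product formula (Theorem \ref{main}).
We also decide which polyhedral cones cut out subalgebras of $A(\DD)$
(Theorem \ref{cones}). These subalgebras play the role of normal affine embeddings.

It follows, for example, that outside type $A$ the minimal nilpotent orbit has
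exactly one spherical quantization besides the graded one. The sphere
$Spin_7/G_2$ has only the graded one. For an irreducible non-Hermitian symmetric
space, every spherical quantization without invariant ideals is Letzter's
algebra, up to a 2-cocycle of a finite abelian group (Theorem \ref{sym}).

Donin observed that all quantizations of an orbit agree on the functions constant
along a polarization. Our proof rests on a rigidity of a similar kind. Once the
highest weight vectors are inverted, the algebra and the action of the Borel part
of $U_q(\g)$ depend only on $\Xi$ and $\omega$. The reason is the inequality
$q^{(\la,\la)}\neq1$ for $\la\neq0$. It remains to find the possible operators
$F_i$, and this reduces to computations in ranks one and two.

The localization is a quantum form of the local structure theorem of \cite{BLV}.
For the quantum base affine space it was studied by Joseph \cite{Jo}, and related
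factorizations of module algebras appear in \cite{BS}. The operators (\ref{B})
below, which the classification forces on us, generalize Letzter's generators.
The partial isometry $\tau$ is reminiscent of the triples of \cite{BD}.
We do not treat roots of unity or non-spherical varieties, and among the
subalgebras of $A(\DD)$ we list only those cut out by polyhedral cones.

The plan of the paper is the following. Section 2 fixes the notation. In Section 3
we describe the localization, and in Section 4 its derivations. Section 5 contains
the computations in ranks one and two. The classification is proved in Section 6
and applied in Section 7.

\section{Preliminaries}

\subsection{Quantum groups}\label{qg}
Let $\Lambda$ be the character lattice of a maximal torus of $G$, and $\al_i$,
$i\in I$, the simple roots. We fix a positive definite rational Weyl invariant form
on $\Lambda$ with $(\al_i,\al_i)\in2\Z$. Put $\la_i=2(\la,\al_i)/(\al_i,\al_i)$,
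$a_{ij}=(\al_j)_i$, and $Q^+=\sum\N\al_i$, where $0\in\N$. We write $\mu\le\la$ if
$\la-\mu\in Q^+$. Let $q=e^\hbar$, $q^x=e^{\hbar x}$, and
$q_i=q^{(\al_i,\al_i)/2}$. Since $q$ is not a root of unity, $q^x\ne1$ for every
rational $x\neq0$.

All modules are $\Lambda$-graded, $V=\bigoplus V[\mu]$, and $K_\la$ acts on $V[\mu]$
by $q^{(\la,\mu)}$. The algebra $U=U_q(\g)$ is generated by the $K_\la$ and by
elements $E_i,F_i$ of weights $\pm\al_i$. With $K_i=K_{\al_i}$, they satisfy
\begin{equation}\label{EF}
[E_i,F_j]=\de_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}}
\end{equation}
and the Serre relations. The coproduct is
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad
\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i.$$
Let $U^+$ and $U^-$ be generated by the $E_i$ and the $F_i$, respectively.
A vector is {\em singular} if all $E_i$ kill it.

We use the following standard facts, \cite{Ja}, \cite{APW}. Finite dimensional
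modules are semisimple. The simple module $V_\la$ of highest weight $\la$ has the
classical character and equals $U^-/\sum U^-F_i^{\la_i+1}$. For $i\neq j$ put
\begin{equation}\label{serre}
S_{ij}(Y)=\prod_{n=0}^{-a_{ij}}\bigl(L-q_i^{a_{ij}+2n}R\bigr)Y,
\qquad LY=F_iY,\quad RY=YF_i .
\end{equation}
The Serre relations for the $F_i$ read $S_{ij}(F_j)=0$. Before they are imposed,
$S=S_{ij}(F_j)$ commutes with all $E_l$ and satisfies
$\Delta S=S\otimes K_\be^{-1}+1\otimes S$, where $-\be$ is its weight.

For $X\subset I$ let $U_X$ be generated by $E_j,F_j,K_j^{\pm1}$, $j\in X$, and let
$w_X$ be the longest element of its Weyl group. We write $\la\perp X$ if $\la_j=0$
for $j\in X$. Put
$$J=\sum_{j\in X}E_jU^+,\qquad n(\be)=\dim(U^+/J)[\be].$$
For dominant $\la\perp X$ the presentation of $V_\la$ gives
\begin{equation}\label{dim}
\dim V_\la[\la-\be]\le n(\be),\quad
\text{with equality if $\la_i\ge\hgt\be$ for all $i\notin X$.}
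\end{equation}

\subsection{Spherical algebras}
A {\em spherical algebra} is a unital $U$ module algebra without zero divisors
of the form
$$A=\bigoplus_{\la\in\Gamma}A_\la,\qquad A_\la\simeq V_\la,$$
where $\Gamma$ is a set of dominant weights. Let $a_\la\in A_\la$ be a highest
weight vector. The product $a_\la a_\mu$ is a nonzero singular vector. Hence
$\Gamma$ is a monoid, the {\em weight monoid}, and
$a_\la a_\mu=\omega(\la,\mu)a_\mu a_\la$ for an alternating bicharacter $\omega$ of
the {\em weight lattice} $\Xi=\Z\Gamma$.

For any sublattice $\Xi\subset\Lambda$ we put
$$X=\{j\in I:(\al_j,\Xi)=0\},\qquad I_0=\{i\in I:\al_i\perp X\}.$$
For each pair $(\Xi,\omega)$ we fix, once and for all, a skew-symmetric bilinear
form $\lr{\cdot,\cdot}$ on $\Lambda\otimes\C$ such that
$\omega(\la,\mu)=q^{2\lr{\la,\mu}}$ on $\Xi$. If $\omega=1$ we take the zero form.

The basic example is $P_X=\bigoplus V_\la$, the sum over all dominant $\la\perp X$,
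with the Cartan product. It has no zero divisors, being a subalgebra of $\C_q[G]$,
\cite{Jo}. Its highest weight vectors $v_\la$ commute.

\section{The open cell}

Until Subsection \ref{model}, $A$ is a spherical algebra.

\begin{lem}\label{ore}
The nonzero multiples of the $a_\la$ form an Ore set. The localization $A^\circ$ is
a $U$ module algebra. It is a sum of finite dimensional graded subspaces stable
under conjugation by all $a_\la$.
\end{lem}

\begin{proof}
For $\mu\in\Xi$ and $\be\in Q^+$ put
$W(\mu,\be)=\bigoplus_{\nu\in\Gamma,\,\nu\le\mu}A_\nu[\mu-\be]$. Only the weights
$\nu=\mu-\ga$ with $\ga\in\Xi$, $0\le\ga\le\be$, contribute. By (\ref{dim}),
$\dim W(\mu,\be)\le\sum_\ga n(\be-\ga)$. Equality holds if all these $\mu-\ga$ lie in
$\Gamma$ and $(\mu-\ga)_i\ge\hgt\be$ for $i\notin X$. We then call $\mu$ deep.
The monoid $\Gamma$ generates $\Xi$ and contains a weight $\la$ with $\la_i>0$ for
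all $i\notin X$. So any $\mu$ becomes deep after adding a suitable element of
$\Gamma$, and it stays deep after adding more.

Multiplication by $a_\la$ on either side maps $W(\mu,\be)$ injectively into
$W(\mu+\la,\be)$. For deep $\mu$ we therefore have
\begin{equation}\label{W}
a_\la W(\mu,\be)=W(\mu+\la,\be)=W(\mu,\be)a_\la .
\end{equation}
Given $b\in W(\mu,\be)$ with $\mu$ arbitrary, choose $\nu\in\Gamma$ such that
$\mu+\nu-\la$ is deep. Then $a_\nu b\in Aa_\la$ and $ba_\nu\in a_\la A$. This gives
the Ore condition. The spaces $a_\nu^{-1}W(\mu,\be)$ with $\mu$ deep span $A^\circ$,
and (\ref{W}) shows that they are stable under conjugation.

The skew derivations $E_i,F_i$ extend uniquely to the Ore localization. Each of the
relations (\ref{EF}) and each Serre relation asserts the vanishing of a skew
derivation. These vanish on $A$, hence on $A^\circ$.
\end{proof}

\subsection{}
Call a graded $U^+$ module {\em locally nilpotent} if each vector is killed by
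$U^+[\be]$ for all but finitely many $\be$. Since $E_i(a_\nu^{-1}b)$ is a nonzero
multiple of $a_\nu^{-1}E_i(b)$, the module $A^\circ$ is locally nilpotent. For the
same reason its singular vectors have a basis $a_\la$, $\la\in\Xi$. We normalize it
so that
\begin{equation}\label{norm}
a_\la a_\mu=q^{\lr{\la,\mu}}a_{\la+\mu}.
\end{equation}
This fixes the $a_\la$ up to a character of $\Xi$. Consider the commuting
automorphisms
$$\varphi_\la(b)=a_\la K_\la(b)a_\la^{-1},\qquad\la\in\Xi,$$
and the characters $\chi_\mu(\la)=q^{2\lr{\la,\mu}+(\la,\mu)}$ of $\Xi$. Let
$A^\circ(\mu)$ be the subspace on which every $\varphi_\la$ acts by $\chi_\mu(\la)$.

\begin{prop}\label{grading}
The decomposition $A^\circ=\bigoplus_{\mu\in\Xi}A^\circ(\mu)$ is an algebra grading.
Each $A^\circ(\mu)$ is a graded $U^+$ submodule with weights $\le\mu$. Its singular
vectors and its vectors of weight $\mu$ are the multiples of $a_\mu$.
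\end{prop}

\begin{proof}
We have $E_i(a_\la ba_\la^{-1})=q^{(\la,\al_i)}a_\la E_i(b)a_\la^{-1}$ and
$E_iK_\la=q^{-(\la,\al_i)}K_\la E_i$. So $\varphi_\la$ commutes with $U^+$.
By Lemma \ref{ore}, $A^\circ$ is the sum of the joint generalized eigenspaces of the
$\varphi_\la$, and these are graded $U^+$ submodules. Each nonzero one contains a
singular vector $a_\mu$, and $\varphi_\la(a_\mu)=\chi_\mu(\la)a_\mu$.
The characters $\chi_\mu$ are pairwise distinct, because
$$\chi_\mu(\la)/\chi_\nu(\la)=q^{(\la,\la)}\neq1\qquad\text{for }\la=\mu-\nu\neq0 .$$
Hence the generalized eigenspace of $\chi_\mu$ has only one singular line,
$\C a_\mu$. Every nonzero weight vector in it can be raised to $a_\mu$, which gives
the claims about weights. On this space $\varphi_\la-\chi_\mu(\la)$ kills the vectors
of weight $\mu$. Its image is thus a graded $U^+$ submodule which does not contain
$a_\mu$, so it is zero. Finally, $\chi_\mu\chi_\nu=\chi_{\mu+\nu}$.
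\end{proof}

We say that the elements of $A^\circ(\mu)[\mu-\de]$ have {\em degree} $\mu$ and
{\em depth} $\de$. Let $\ep$ be the functional on $A^\circ$ which takes each $a_\mu$
to 1 and vanishes in all nonzero depths. For weight vectors $a,b$ we have
\begin{equation}\label{eps}
\ep(ab)=q^{\lr{\wt a,\wt b}}\ep(a)\ep(b).
\end{equation}

\begin{prop}\label{cofree}
a) $\ep E_j=0$ for $j\in X$, and $\ep$ does not vanish on any nonzero graded $U^+$
submodule.

b) Let $V$ be a locally nilpotent graded $U^+$ module. Let $f$ be a functional on $V$
which vanishes in the weights outside $\Xi$ and satisfies $fE_j=0$ for $j\in X$. Then
$f=\ep\hat f$ for a unique weight preserving $U^+$ linear map $\hat f:V\to A^\circ$.
\end{prop}

\begin{proof}
a) Suppose $E_jb=a_\mu$. Multiplying by a suitable $a_\nu$ we get
$a_{\mu+\nu}\in E_jA$. This is impossible for $j\in X$, since
$A_{\mu+\nu}[\mu+\nu-\al_j]=0$. The second claim holds because such a submodule
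contains some $a_\mu$.

b) To $b\in A^\circ(\mu)[\mu-\be]$ assign the functional $u\mapsto\ep(ub)$ on
$(U^+/J)[\be]$. By a), this map is well defined and injective. The dimension of its
source does not depend on $\mu$. For $\la\in\Gamma$ the projection
$A_\la\to A^\circ(\la)$ is $U^+$ linear and fixes $a_\la$, so it is injective. By
(\ref{dim}), the source has dimension at least $n(\be)$, and our map is bijective.
Thus $A^\circ[\eta]$ is the sum of the duals of $(U^+/J)[\be]$ over all $\be$ with
$\eta+\be\in\Xi$. The vector $\hat f(v)$ can and must be defined as the functional
$u\mapsto f(uv)$.
\end{proof}

\subsection{The model}\label{model}
Now let $\Xi\subset\Lambda$ be any sublattice and $\omega$ an alternating bicharacter
of $\Xi$. Apply the above to $P_X$. The grading of $P_X$ by highest weights extends
to $P_X^\circ$. Its component of degree $\mu$ is stable under $U$ and the
$\varphi_\la$, and its only singular line is $\C v_\mu$. So this component equals
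$P_X^\circ(\mu)$. Put
$$\HH=\bigoplus_{\mu\in\Xi}\HH(\mu),\qquad \HH(\mu)=P^\circ_X(\mu),\qquad a_\mu=v_\mu,$$
and multiply the product of $\HH(\mu)$ and $\HH(\nu)$ by $q^{\lr{\mu,\nu}}$. We get a
$U$ module algebra. It has no zero divisors, since it is graded by a lattice and has
no homogeneous zero divisors. Formulas (\ref{norm}), (\ref{eps}) and Propositions
\ref{grading}, \ref{cofree} hold for $\HH$. We denote the action of $F_i$ on $\HH$
by $F_i^0$. It preserves degrees, so $\ep F_i^0=0$.

\begin{cor}\label{iso}
Let $A$ be a spherical algebra with invariants $\Xi,\omega$. There is an algebra
isomorphism $A^\circ\to\HH$ which preserves the weights, the action of $U^+$,
and $\ep$.
\end{cor}

\begin{proof}
Proposition \ref{cofree} gives mutually inverse $U^+$ linear maps preserving $\ep$.
Let $\Phi:A^\circ\to\HH$ be one of them. The maps $a\otimes b\mapsto\Phi(ab)$ and
$a\otimes b\mapsto\Phi(a)\Phi(b)$ are $U^+$ linear. By (\ref{eps}) they have the same
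composite with $\ep$, so they coincide.
\end{proof}

For $k\notin X$ let $\xi_k$ span $\HH(0)[-\al_k]$, and put
$$N_k=U_X\xi_k,\qquad\de_k=w_X\al_k .$$

\begin{lem}\label{gen}
The $U_X$ module $N_k$ is simple, finite dimensional, and has lowest weight $-\de_k$.
The algebra $\HH(0)$ is generated by the $N_k$.
\end{lem}

\begin{proof}
We work in $P_X^\circ$. Let $v=v_\la$, where $\la_i>0$ for all $i\notin X$. Then
$F_kv$ is a nonzero multiple of $\xi_kv$. Right multiplication by $v$ identifies
$N_k$ with $U_XF_kv\subset V_\la$, and $F_kv$ is a highest weight vector for $U_X$.
This proves the first claim.

Let $N'$ be the subalgebra generated by the $N_k$. It is stable under $F_j$ for
$j\in X$. For $b\in\HH(0)[-\be]$ we have $vb=q^{(\la,\be)}bv$. Applying $F_i$ with
$i\notin X$, we get
$$\bigl(q^{(\la,\al_i)}-q^{-(\la,\al_i)}\bigr)F_i(b)v
=bF_i(v)-q^{(\al_i-\la,\be)}F_i(v)b .$$
So $F_ib\in\C b\xi_i+\C\xi_ib$. Hence $N'v$ is stable under $U^-$ and contains
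$V_\la$. Taking $\la$ large and using (\ref{dim}), we obtain $N'=\HH(0)$.
\end{proof}

\section{Derivations of the open cell}

\subsection{}
Let $0\ne\be\in Q^+$. A {\em $\be$-derivation} is an operator $D$ of weight $-\be$
on $\HH$ such that
$$D(ab)=D(a)K_\be^{-1}(b)+aD(b).$$
For example, a vector $a$ of weight $-\be$ gives the $\be$-derivation
$\inn(a):b\mapsto ba-aK_\be^{-1}(b)$. It commutes with $U^+$ if $a$ is singular.

We regard functions on $\Lambda$ as operators on graded spaces, and put
$$\ka_\be(\la)=q^{-2\lr{\be,\la}-(\be,\la)},\qquad\ka_i=\ka_{\al_i}.$$
Note that $\ka_\be(\be)\neq1$. By Lemma \ref{gen}, $n(\de_k)=1$. Fix a monomial $Z_k$
of weight $\de_k$ in the $E_i$ which does not lie in $J$. If $k\in I_0$ then
$Z_k=E_k$. Define
$$\sF_i=F_i\circ q^{-\lr{\al_i,\cdot}},\qquad
\sE_k=q_k^{-2}(q_k-q_k^{-1})\,Z_k\circ q^{\lr{\de_k,\cdot}-(\de_k,\cdot)} .$$

We call a pair $(\be,k)$ with $k\notin X$ {\em resonant} if
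\begin{equation}\label{res}
\be+\de_k\in\Xi\quad\text{and}\quad
\omega(\be+\de_k,\la)=q^{(\de_k-\be,\la)}\ \text{ for all }\la\in\Xi .
\end{equation}
Let $(\be,k)$ and $(\be',l)$ be resonant pairs, possibly equal. Evaluate the condition
for each pair at the vector of $\Xi$ given by the other one, and multiply. Since
$\omega$ is alternating, we find
\begin{equation}\label{isom}
(\be,\be')=(\de_k,\de_l)=(\al_k,\al_l).
\end{equation}
Hence $\be-\be'$ and $\al_k-\al_l$ have the same length. In particular, either member
of a resonant pair determines the other.

\begin{prop}\label{der}
The space of $\be$-derivations of $\HH$ commuting with $U^+$ has the following basis,
with at most two elements.

a) If $\be\in\Xi$, the operator $\inn(a_{-\be})$. It has degree $-\be$, and
$$\ep\circ\inn(a_{-\be})\circ q^{-\lr{\be,\cdot}}=\ep(1-\ka_\be).$$

b) If $(\be,k)$ is resonant, an operator $D_{\be,k}$ of degree $-\be-\de_k$ such that
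$$\ep\circ D_{\be,k}\circ q^{-\lr{\be,\cdot}}=\ep\sE_k .$$
\end{prop}

\begin{proof}
Put $f=\ep\circ D\circ q^{-\lr{\be,\cdot}}$. By Proposition \ref{cofree}, the map
$D\mapsto f$ is a bijection from the operators of weight $-\be$ commuting with $U^+$
to the functionals which are supported in the weights $\be+\Xi$ and satisfy $fE_j=0$,
$j\in X$. For such $D$ the map
$a\otimes b\mapsto D(ab)-D(a)K_\be^{-1}(b)-aD(b)$ is $U^+$ linear. So it vanishes if
and only if its composite with $\ep$ does. By (\ref{eps}) this means
\begin{equation}\label{leib}
f(ab)=q^{\lr{\wt a,\wt b}}\bigl(\ka_\be(\wt b)f(a)\ep(b)+\ep(a)f(b)\bigr).
\end{equation}
Depth is an algebra grading, so we may assume that $f$ is supported in a single
depth $\de$.

Let $\de=0$. Then $f=0$ unless $\be\in\Xi$. The function $g(\la)=f(a_\la)$ satisfies
$g(\la+\mu)=\ka_\be(\mu)g(\la)+g(\mu)$. Exchanging $\la$ and $\mu$ and taking
$\mu=\be$, we see that $g$ is a multiple of $1-\ka_\be$. The formula in a) follows
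from (\ref{eps}).

Let $\de\neq0$. By (\ref{leib}), $f$ kills any product of two elements of nonzero
depth. By Lemma \ref{gen} it is supported on the spaces $N_ka_\la$. Since $fE_j=0$ for
$j\in X$, we may assume $\de=\de_k$. Then $f$ is determined by its value on a lowest
weight vector $b\in N_k$. If $f(b)\ne0$, then $\be+\de\in\Xi$. Moreover,
$$a_\la b=q^{(\la,\de)}ba_\la,\qquad f(a_\la b)=q^{\lr{\de,\la}}f(b),\qquad
f(ba_\la)=q^{-\lr{\de,\la}}\ka_\be(\la)f(b).$$
These three equalities give (\ref{res}).

Conversely, let $(\be,k)$ be resonant and $f=\ep\sE_k$. Then $f\neq0$. Also $fE_j=0$
for $j\in X$, because $-\de_k-\al_j$ is not a weight of $\HH(0)$. In each term of
$\Delta Z_k-Z_k\otimes1-K_{\de_k}\otimes Z_k$, one factor involves only generators
$E_j$ with $j\in X$, at least one of them, and $\ep$ kills its image. It follows that
$f$ satisfies (\ref{leib}) with $\ka_\be(\la)$ replaced by
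$q^{2\lr{\de_k,\la}-(\de_k,\la)}$. By (\ref{res}) these two characters agree on $\Xi$,
which is all that is needed. The degree of $D_{\be,k}$ is read off from the equality
$\ep(uDb)=\ep(Dub)$, $u\in U^+$.
\end{proof}

\begin{defn}
A {\em datum} $\DD=(\Xi,\omega,\tau,c,s)$ consists of
\begin{itemize}
\item a sublattice $\Xi\subset\Lambda$ with an alternating bicharacter $\omega$;
\item a map $\tau$ from a subset $I_\tau\subset I\setminus X$ to $I\setminus X$ such
that all pairs $(\al_i,\tau i)$ are resonant;
\item numbers $c_i$, $i\in I$, with $c_i\neq0$ exactly for $i\in I_\tau$;
\item numbers $s_i$, $i\in I$, with $s_i=0$ unless $\al_i\in\Xi$.
\end{itemize}
For $i\in I_\tau$ put $\ga_i=\al_i+\de_{\tau i}$. Two data with the same
$\Xi,\omega,\tau$ are {\em equivalent} if $s_i'=\chi(\al_i)s_i$ and
$c'_i=\chi(\ga_i)c_i$ for a character $\chi$ of $\Xi$.
\end{defn}

By (\ref{isom}), $\tau$ is an injective isometry. Since $\ga_i\perp X$, we have
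$i\in I_0$ if and only if $\tau i\in I_0$. The notation $\tau i\ne j$ includes the
case $i\notin I_\tau$.

A datum defines $\al_i$-derivations of $\HH$ satisfying (\ref{EF}):
\begin{equation}\label{F}
F_i=F_i^0+s_i\inn(a_{-\al_i})+c_iD_{\al_i,\tau i}.
\end{equation}
Terms with zero coefficient are omitted. The three terms have degrees $0$, $-\al_i$,
and $-\ga_i$. By Proposition \ref{der},
\begin{equation}\label{B}
\ep B_i=0,\qquad\text{where}\quad B_i=\sF_i-s_i(1-\ka_i)-c_i\sE_{\tau i}.
\end{equation}

\begin{cor}\label{datum}
Let $A$ be a spherical algebra. Under the isomorphism $A^\circ\simeq\HH$, the $F_i$
act by (\ref{F}) for a unique datum. As the normalization (\ref{norm}) varies, this
datum runs over one equivalence class.
\end{cor}

\begin{proof}
The operator $F_i-F_i^0$ is an $\al_i$-derivation commuting with $U^+$, so
Proposition \ref{der} applies. A pair $(\al_i,k)$ with $i\in X$ is never resonant,
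because $(\al_i+\de_k,\al_i)>0$. If we replace $a_\la$ by $\chi(\la)a_\la$, then $\ep$
is divided by $\chi(\la)$ in weight $\la$. By (\ref{B}), $s_i$ and $c_i$ are
multiplied by $\chi(\al_i)$ and $\chi(\ga_i)$.
\end{proof}

\section{Integrability and the Serre relations}

\subsection{}
In this section we fix a datum and let the $F_i$ act on $\HH$ by (\ref{F}). Put
$$p_{ij}=q^{(\al_i,\al_j)+2\lr{\al_i,\al_j}} .$$
For $k\in I_0$ relation (\ref{EF}) becomes
\begin{equation}\label{comm}
\sE_k\sF_l-p_{lk}\sF_l\sE_k=\de_{kl}(1-K_k^{-2}).
\end{equation}

We call $i$ a {\em loop} if $\tau i=i\in I_0$. For a loop we choose $x_i,y_i$ such that
$$x_i+y_i=s_i,\qquad (q_i^2-1)x_iy_i=c_i .$$
For all other $i$ we put $x_i=s_i$, $y_i=0$. For $\la\in\Xi$ with $\la_i\geq0$ define
\begin{equation}\label{Pi}
\Pi_i(\la)=\prod_{m=0}^{\la_i}\bigl(1-q_i^{2m}\ka_i(\la)\bigr)
\bigl(x_i-q_i^{2m}\ka_i(\la)y_i\bigr).
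\end{equation}
For a loop, the next statement is a form of Koornwinder's computation of the spectrum
of a twisted primitive element, \cite{Kw}.

\begin{prop}\label{rank1}
Let $\la\in\Xi$ and $\la_i\ge0$. Then $F_i^{\la_i+1}a_\la$ is killed by all $E_l$,
and it is zero if and only if $\Pi_i(\la)=0$.
\end{prop}

\begin{proof}
The first claim follows from (\ref{EF}). Put $n=\la_i$, $t=q_i^2$, $z=\ka_i(\la)$,
$x=x_i$, $y=y_i$, and $P_r=\ep(\sF_i^ra_\la)$. It is enough to show that
$P_{n+1}=\Pi_i(\la)$. By (\ref{B}),
$$P_{r+1}=s_i(1-zt^r)P_r+c_i\,\ep(\sE_{\tau i}\sF_i^ra_\la).$$
If $i$ is not a loop, the last term vanishes, since either $c_i=0$ or $Z_{\tau i}$
contains some $E_l$ with $l\neq i$. The claim follows in this case.

Let $i$ be a loop. Then (\ref{res}) gives $z^2t^n=1$, and (\ref{comm}) gives
$$P_{r+1}=(x+y)(1-zt^r)P_r-xy(1-t^r)(1-z^2t^{r-1})P_{r-1}.$$
Write $(u)_r=\prod_{m=0}^{r-1}(1-ut^m)$. The recursion says that the series
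$P(w)=\sum P_rw^r/(t)_r$ satisfies
$$(1-xw)(1-yw)P(w)=(1-zxw)(1-zyw)P(tw).$$
The series $g(w)=\sum (z)_rw^r/(t)_r$ satisfies $(1-w)g(w)=(1-zw)g(tw)$. Hence
$P(w)=g(xw)g(yw)$ and
$$P_{n+1}=\sum_{l=0}^{n+1}\frac{(t)_{n+1}}{(t)_l(t)_{n+1-l}}\,
(z)_{n+1-l}(z)_l\,x^{n+1-l}y^l .$$
Since $1-zt^m=-zt^m(1-zt^{n-m})$, we have
$(z)_{n+1-l}(z)_l=(-z)^lt^{l(l-1)/2}(z)_{n+1}$. The Gauss binomial formula now gives
(\ref{Pi}).
\end{proof}

\begin{defn}\label{adm}
Let $\Gamma(\DD)$ be the set of dominant $\la\in\Xi$ such that $\Pi_i(\la)=0$ for all
$i\in I$. The datum $\DD$ is {\em admissible} if the following conditions hold.

\smallskip
(A1) There are no $i\notin X$, $j\in X$ with $\tau i=i$, $\de_i=\al_i+\al_j$,
and $a_{ij}=-1$.

(A2) If $i\in I_0$ and $\tau i=j\neq i$, then one of the following holds:
\begin{itemize}
\item[(i)] $c_i=(q_i^2-1)s_is_j$;
\item[(ii)] $a_{ij}=0$, $\tau j=i$, $s_i=s_j=0$, and $c_i=p_{ij}c_j$;
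\item[(iii)] $a_{ij}=-1$ and $s_i=s_j=0$.
\end{itemize}

(A3) If $i\neq j$, $\tau i\ne j$, $\tau j\neq i$, and $s_j\ne0$, then
$\Pi_i(-\al_j)=0$.

(A4) $\Gamma(\DD)$ generates $\Xi$.
\end{defn}

Condition (A1) is the one used in \cite{RV} to define generalized Satake diagrams.

\begin{prop}\label{rank2}
The operators (\ref{F}) satisfy the Serre relations if and only if
{\rm (A1)--(A3)} hold.
\end{prop}

\begin{proof}
Fix $i\neq j$. Put $m=1-a_{ij}$, $\be=m\al_i+\al_j$, and $S=S_{ij}(F_j)$. By
Subsection \ref{qg}, $S$ is a $\be$-derivation commuting with $U^+$. We expand it by
means of (\ref{F}) and compare degrees with Proposition \ref{der}.

Suppose that $D_{\be,k}$ occurs in $S$. The coefficient of $\al_k$ in $\be+\de_k$ is
larger than in $\be$, so $k=\tau l$ for some $l\in\{i,j\}$. Then $(\be,k)$ and
$(\al_l,k)$ are both resonant. This gives $\be=\al_l$, which is absurd. Hence
\begin{equation}\label{S}
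S\in\C\inn(a_{-\be})\ \text{ if }\be\in\Xi,\qquad S=0\ \text{ otherwise.}
\end{equation}
In particular, $S$ is homogeneous of degree $-\be$. We consider three cases.

\smallskip
{\em Case 1: $j\in X$.} Here $F_j=F_j^0$. If $S\neq0$, the summand $\al_j$ of $\be$
must come from $\ga_i$, and $\ga_i\le\be$. This forces $\tau i=i$ and
$\de_i=\al_i+\al_j$. Then $i\notin I_0$, so $s_i=0$, $\be=\ga_i$, and $a_{ij}=-1$.
This is the configuration excluded by (A1).

Conversely, in this configuration $Z_i=E_iE_j$, $\ep F_j=0$, and $F_ja_\la=0$.
So $\ep(Sa_\la)$ is a nonzero multiple of
$c_i\ep(E_iE_jF_jF_ia_\la)=c_i\ep(E_iF_ia_\la)$. This is nonzero for $\la=\ga_i$.

\smallskip
{\em Case 2: $j\notin X$, $\tau i\neq j$, $\tau j\neq i$.} No term of $F_i$ has a
degree involving $\al_j$. Also, $\ga_j\not\le\be$ when $\ga_j$ is defined. So only the
middle term of $F_j$ in (\ref{F}) contributes to the degree $-\be$, and
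$S=s_jS_{ij}(\inn(a_{-\al_j}))$.

Let $\ell(a)$ and $r(a)$ be the left and right multiplications by a vector $a$ of
weight $-\eta$. In the notation of (\ref{serre}), the Leibniz rule gives
\begin{align*}
\bigl(L-q^{(\al_i,\eta)}R\bigr)\,r(a)&=r(F_ia),\\
\bigl(L-q^{-(\al_i,\eta)}R\bigr)\bigl(\ell(a)K_\eta^{-1}\bigr)
&=\ell(F_ia)K_{\eta+\al_i}^{-1}.
\end{align*}
For $\eta=\al_j+n\al_i$, $0\le n<m$, either line runs through the factors of
(\ref{serre}). Thus $S=s_j\inn(F_i^ma_{-\al_j})$. By Proposition \ref{rank1},
$S=0$ if and only if $s_j=0$ or $\Pi_i(-\al_j)=0$. This is (A3).

\smallskip
{\em Case 3: $\tau i=j$ or $\tau j=i$.} If $i,j\notin I_0$, then $\be$ is not
orthogonal to $X$, and $S=0$ by (\ref{S}). Let $i,j\in I_0$. Since $\tau$ is an
injective isometry, neither node is a loop, $q_i=q_j$, and $m\le2$. Put $t=q_i^2$ and
$p=p_{ij}$. Up to a nonzero constant,
$$S\circ q^{-\lr{\be,\cdot}}=\mathsf S:=
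\begin{cases}
\sF_i\sF_j-p\sF_j\sF_i,&m=1,\\
\sF_i^2\sF_j-p(1+t)\sF_i\sF_j\sF_i+p^2t\,\sF_j\sF_i^2,&m=2.
\end{cases}$$

Let $w$ be a word in $\sF_i,\sF_j$. We compute $\ep(wa_\la)$ by applying (\ref{B}) to
the first letter and moving $\sE_k$ to the right with (\ref{comm}). Only
$k\in\{i,j\}$ contribute. If $k=\tau l$, then $K_k^{-2}=\ka_{\ga_l}$ on $\Xi$, by
(\ref{res}). So the function $\la\mapsto\ep(wa_\la)$ is a linear combination of the
characters $\ka_\ga$, $\ga\in\Xi\cap Q^+$, which are pairwise distinct on $\Xi$. Let
$\psi(w)$ be the coefficient of the trivial character. By (\ref{S}) and Proposition
\ref{der} a), $S=0$ if and only if $\psi(\mathsf S)=0$.

Put $c_{lk}=c_l$ if $\tau l=k$, and $c_{lk}=0$ otherwise. The procedure just described
gives $\psi(1)=1$ and
$$\psi(\sF_lw)=s_l\psi(w)+\sum_{k\in\{i,j\}}c_{lk}\psi(\partial_kw),$$
where $\partial_k1=0$ and $\partial_k(\sF_lw)=\de_{kl}w+p_{lk}\sF_l\partial_kw$.
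(A similar recursion defines the star products of \cite{KY}.) Hence
$\psi(\sF_i\sF_j)=s_is_j+c_{ij}$ and
\begin{align*}
\psi(\sF_i^2\sF_j)&=s_i\bigl(s_is_j+(1+p)c_{ij}\bigr),\\
\psi(\sF_i\sF_j\sF_i)&=s_i\bigl(s_is_j+c_{ij}+c_{ji}\bigr),\\
\psi(\sF_j\sF_i^2)&=s_i\bigl(s_is_j+(1+t)c_{ji}\bigr).
\end{align*}
We obtain
\begin{equation}\label{psi}
\psi(\mathsf S)=
\begin{cases}
(1-p)s_is_j+c_{ij}-pc_{ji},&m=1,\\
s_i(1-pt)\bigl((1-p)s_is_j+c_{ij}-p(1+t)c_{ji}\bigr),&m=2.
\end{cases}
\end{equation}

Now consider the relations for $(i,j)$ and $(j,i)$ together, and assume $\tau i=j$.
Since $\al_i+\al_j\in\Xi$, either both roots lie in $\Xi$ or neither does.

If neither does, then $s_i=s_j=0$. By (\ref{psi}) the two relations hold exactly in
the cases (ii) and (iii).

If both do, then $\tau j\neq i$, for otherwise (\ref{res}) would make $\al_i-\al_j$
orthogonal to $\Xi$. Condition (\ref{res}) at $\la=\al_j$ gives $p_{ij}=t$, whence
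$p_{ji}=t^{a_{ij}-1}$. Put $d=c_i-(t-1)s_is_j$. By (\ref{psi}), the two relations are
equivalent to $d=0$ for $m=1$, and to $s_id=s_jd=0$ for $m=2$. So they hold exactly
in the cases (i) and (iii).
\end{proof}

\section{Classification of spherical algebras}

\subsection{}
Let $\DD$ satisfy (A1)--(A3). By Proposition \ref{rank2}, the operators (\ref{F}) make
$\HH$ a $U$ module algebra. We denote by $A(\DD)$ the sum of its finite dimensional
submodules. This is a subalgebra. We call a spherical algebra {\em maximal} if it is
not properly contained in a spherical algebra with the same weight lattice.

\begin{thm}\label{main}
Let $G$ be a connected reductive group, and let $q$ not be a root of unity.

a) For an admissible datum $\DD$, the algebra $A(\DD)$ is spherical, with weight
monoid $\Gamma(\DD)$ and datum $\DD$.

b) The datum $\DD$ of any spherical algebra $A$ is admissible, and $A$ is isomorphic
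to a $U$ module subalgebra of $A(\DD)$.

c) Two spherical algebras are isomorphic if and only if they have equal weight monoids
and equivalent data.

d) The map $\DD\mapsto A(\DD)$ is a bijection between the equivalence classes of
admissible data and the isomorphism classes of maximal spherical algebras.
\end{thm}

\begin{proof}
a) The algebra $\HH$ has no zero divisors, and its singular weight vectors are the
multiples of the $a_\la$. The vector $a_\la$ generates a finite dimensional module if
and only if $\la$ is dominant and $F_i^{\la_i+1}a_\la=0$ for all $i$. By Proposition
\ref{rank1}, $A(\DD)$ is spherical with weight monoid $\Gamma(\DD)$. So far we have
not used (A4).

By (A4) the weight lattice is $\Xi$. The localization $A(\DD)^\circ$ is a subalgebra
of $\HH$ with the same automorphisms $\varphi_\la$. So its functional $\ep$ is the
restriction of that of $\HH$, and (\ref{B}) shows that its datum is $\DD$.

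b) By Corollary \ref{datum}, $A^\circ$ is the algebra $\HH$ with the operators
(\ref{F}). They satisfy the Serre relations by Lemma \ref{ore}, so (A1)--(A3) hold.
Then $A\subset A(\DD)$, and this inclusion implies (A4).

c) The weight monoid and the class of the datum are invariants, by Corollary
\ref{datum}. If they agree for two algebras, we may normalize the $a_\la$ so that the
data are equal. By b), both algebras are then identified with the same submodule of
$A(\DD)$.

d) If $A\subset A'$ are spherical with the same lattice, then they have the same
datum, by the argument used in a). Hence $A$ is maximal if and only if $A=A(\DD)$.
\end{proof}

The algebra $A(\DD)$ can also be described by linear equations.

\begin{prop}\label{frob}
Let $\DD$ satisfy {\rm(A1)--(A3)}, and let $V$ be a finite dimensional $U$ module. The
map $\Phi\mapsto\ep\Phi$ identifies $\operatorname{Hom}_U(V,A(\DD))$ with the space of
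$f\in V^*$ which vanish in the weights outside $\Xi$ and satisfy
$$fE_j=0\quad(j\in X),\qquad fB_i=0\quad(i\in I).$$
\end{prop}

\begin{proof}
These conditions are necessary by (\ref{B}) and Proposition \ref{cofree} a). Given such
an $f$, take $\hat f:V\to\HH$ from Proposition \ref{cofree} b). The map
$\hat fF_i-F_i\hat f$ commutes with $U^+$, and its composite with $\ep$ is zero. Hence
it vanishes.
\end{proof}

\subsection{}
Put $\Sigma=\{\al_i:s_i\neq0\}\cup\{\ga_i:i\in I_\tau\}$. By (\ref{F}), the module
$A_\la=U^-a_\la$ lies in the sum of the $\HH(\la-\eta)$, $\eta\in\N\Sigma$. Looking at
the degrees of singular vectors, we get
\begin{equation}\label{tails}
A_\la A_\mu\subset\bigoplus_{\eta\in\N\Sigma}A_{\la+\mu-\eta}.
\end{equation}
Thus $\Sigma$ plays the role of the set of spherical roots.

\begin{thm}\label{cones}
Let $\DD$ be admissible, and let $C(\DD)$ be the real cone spanned by $\Gamma(\DD)$.
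Let $C\subset\Xi\otimes\mathbb R$ be a rational polyhedral cone such that
$\Gamma=\Gamma(\DD)\cap C$ generates $\Xi$. The following are equivalent.

a) $A=\bigoplus_{\la\in\Gamma}A(\DD)_\la$ is a subalgebra.

b) If a linear form $h$, nonnegative on $C$, defines a facet of $C$ which meets the
interior of $C(\DD)$, then $h\le0$ on $\Sigma$.
\end{thm}

\begin{proof}
The two cones have a common interior point. A segment joining it to a point of
$C(\DD)\setminus C$ leaves $C$ at an interior point of $C(\DD)$. So $\Gamma$ is cut out
of $\Gamma(\DD)$ by the forms $h$ mentioned in b). Now (\ref{tails}) shows that b)
implies a).

Assume a), and suppose that such a form $h$ is positive at some $\sigma\in\Sigma$.
Take $\sigma$ of minimal height. If $\sigma=\ga_i$, then $s_i=s_{\tau i}=0$. Indeed,
otherwise $i$ is a loop or satisfies (A2)(i), and $\sigma$ is a sum of two elements of
$\Sigma$, contrary to minimality. Since $\Xi$ contains no nonzero combination of the
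$\al_j$, $j\in X$, it follows that $0$ and $\sigma$ are the only elements of
$\N\Sigma$ which are $\le\sigma$. The same is clear if $\sigma=\al_i$.

Choose $\la\in\Gamma$ in the interior of $C(\DD)$ with $h(\la)=0$. Then $\la_l>0$ for
all $l\notin X$. Passing to a multiple, we may assume $\la_l\ge\hgt\sigma$. Put
$W=A_\la[\la-\sigma]$. Since $2\la-\sigma\notin\Gamma$, formulas (\ref{tails}) and
(\ref{dim}) give
$$a_\la W=A_{2\la}[2\la-\sigma]=Wa_\la .$$
So $W$ is stable under $\varphi_\la$. Also
$W\subset\HH(\la)\oplus\C a_{\la-\sigma}$. We shall show that $\ep(W)\ne0$ and
$\chi_\sigma(\la)\neq1$. It then follows that $a_{\la-\sigma}\in W\subset A_\la$,
which is absurd.

Let $\sigma=\ga_i$. By (\ref{res}), $\chi_\sigma(\la)=q^{2(\al_i,\la)}\neq1$. By
(\ref{dim}), $A_\la$ projects onto the part of $\HH(\la)$ of depth $\de_{\tau i}$. So
there is $v\in A_\la[\la-\de_{\tau i}]$ with $\ep(\sE_{\tau i}v)\neq0$. Then
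$\sF_iv\in W$, and $\ep(\sF_iv)\ne0$ by (\ref{B}).

Let $\sigma=\al_i$. Then $\ep(\sF_ia_\la)=s_i(1-\ka_i(\la))$ and
$\chi_\sigma(\la)=q_i^{2\la_i}\ka_i(\la)$. If $i$ is a loop, we have
$\ka_i(\la)=\pm q_i^{-\la_i}$, and we are done. Otherwise (\ref{Pi}) gives
$\ka_i(\mu)=q_i^{-2m(\mu)}$ with $0\le m(\mu)\le\mu_i$ for all $\mu\in\Gamma(\DD)$.
The function $m$ extends to a linear form on $\Xi$, and $m(\al_i)=1$. So $m(\mu)$ and
$\mu_i-m(\mu)$ are nonzero linear forms, nonnegative on $C(\DD)$. Both are positive at
the interior point $\la$, as required.
\end{proof}

\section{Orbits and symmetric spaces}

In this section $G$ is semisimple and simply connected, the short roots have square
length 2, and $\varpi_i$ are the fundamental weights. If $\Xi$ has rank one, then
$\omega=1$. In that case the datum with $c=s=0$ gives the Cartan product, and we call
the resulting algebra {\em graded}.

\subsection{The group $SL_2$}
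For $\Xi=\Z\al$ all pairs $(s,c)$ are admissible, $\Gamma(\DD)=\N\al$, and $(s,c)$ is
equivalent to $(zs,z^2c)$. This recovers the complex Podle\'s spheres and the quantum
cone. For $\Xi=\Lambda$, condition (A4) holds in two cases. The first is $s=c=0$, which
gives the quantum plane. The second is $x/y=q^r$ with $r$ odd. Then $\Gamma(\DD)$
consists of the even numbers and the odd numbers $\ge|r|$. For $r=\pm1$ we get the
$q$-Weyl algebra.

\begin{cor}
Let $G$ be simple of rank at least two, with highest root $\tilde\al$. Consider the
spherical algebras with the multiplicities of the minimal nilpotent orbit, that is,
with $\Gamma=\N\tilde\al$. Apart from the graded algebra, their isomorphism classes
form a projective line in type $A$ and a single point in all other types.
\end{cor}

\begin{proof}
Here $\Xi=\Z\tilde\al$ contains no simple root. So $s=0$, and (A3) is empty.

Outside type $A$, the set $I\setminus X$ consists of one node $i$, and
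$\al_i+\de_i=\tilde\al$. The pair $(\al_i,i)$ is resonant, $i\notin I_0$, and (A1)
holds. The only parameter is $c_i\in\C$, up to scaling.

In type $A_n$ we have $I\setminus X=\{1,n\}$. The resonant pairs are $(\al_1,n)$ and
$(\al_n,1)$, and both give $\ga_i=\tilde\al$. Condition (A2) is empty for $n>2$ and
holds by (iii) for $n=2$. The parameters are $(c_1,c_n)\in\C^2$, up to a common factor.

In all cases there are no loops, so $\Gamma(\DD)=\N\tilde\al$. It remains to apply
Theorem \ref{main}.
\end{proof}

This is a quantum analogue of the existence and uniqueness of the Joseph ideal,
\cite{Jo2}. No moment map is assumed in it.

\subsection{Two more examples}
The sphere $Spin_7/G_2$ has $\Gamma=\N\varpi_3$. Here $X=\{1,2\}$, and neither $\al_3$
nor $\al_3+\de_3=\al_1+\al_2+2\al_3$ is orthogonal to $X$. So the graded algebra is
the only spherical algebra with these multiplicities.

The map $\tau$ need not be an involution. Let $G=SL_2^3$, and let $\Xi$ consist of the
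weights with $\la_1+\la_2+\la_3$ even. Take
$\lr{\la,\mu}=\frac14\det\bigl((1,1,1),\la,\mu\bigr)$, $\tau i=i+1$ modulo 3, $s_i=1$,
and $c_i=q^2-1$. Then (\ref{res}) and (A1)--(A3) hold. We have
$\ka_1(\la)=q^{-\la_1-\la_2+\la_3}$, and cyclically. By (\ref{Pi}), $\Gamma(\DD)$ is
given by the triangle inequalities. Thus $A(\DD)$ has the multiplicities of
$SL_2^3/SL_2$.

\subsection{Symmetric spaces}
Let $G/K$ be an irreducible symmetric space which is not Hermitian. Let $(X,\tau_0)$
be its Satake diagram, $\theta=-w_X\tau_0$, and
$\Xi'=\{\la\in\Lambda:\theta\la=-\la\}$. Let $\Xi\subset\Xi'$ be defined by the
condition that $\la_i$ is even whenever $\tau_0i=i\in I_0$. By the Cartan--Helgason
theorem, $\C[G/K]$ is multiplicity free, and its weight monoid $\Gamma_\theta$ is the
set of dominant weights in $\Xi$, \cite{He}. This monoid generates $\Xi$, and $X$ is
the set of nodes orthogonal to it. The tables of \cite{Ar} show the following.
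\begin{itemize}
\item[(T1)] $\Xi$ contains no simple root, and $\tau_0$ satisfies (A1).
\item[(T2)] If $\tau_0i\ne i$ for some $i\notin X$, then $X=\varnothing$ and
$a_{i,\tau_0i}=0$.
\item[(T3)] No two $\tau_0$-fixed nodes outside $X$ have the same nonempty set of
neighbors in $X$.
\end{itemize}

Letzter's coideal subalgebra $\mathcal B\subset U$ is generated by $U_X$, by the
$K_\be$ for $\theta$-fixed $\be$ in the root lattice, and by the elements
$$F_i+b_iT_{w_X}(E_{\tau_0i})K_i^{-1},\qquad i\notin X.$$
Here $b_i=b_{\tau_0i}\neq0$, and $T_{w_X}$ is Lusztig's automorphism, \cite{Le},
\cite{Ko}. The quantum symmetric space $A_\theta\subset\C_q[G]$ consists of the
functions on $U$ which vanish on $\mathcal B^+U$, where $\mathcal B^+$ is the
augmentation ideal. Let $\Omega$ be the finite quotient of $\Xi$ by the vectors
$\al_i-\theta\al_i$.

\begin{thm}\label{sym}
The algebra $A_\theta$ is spherical with weight monoid $\Gamma_\theta$, and it is
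graded by the classes of highest weights in $\Omega$. Let $A$ be any $U_q(\g)$ module
algebra with the multiplicities of $\C[G/K]$, without zero divisors, and without
nontrivial invariant two-sided ideals. Then $A$ is isomorphic to the twist of
$A_\theta$ by a 2-cocycle of $\Omega$. In particular, $A\simeq A_\theta$ if $\Omega$
is cyclic.
\end{thm}

\begin{proof}
Consider $\DD'=(\Xi',1,\tau_0,c,0)$ with $I_\tau=I\setminus X$ and $c_i=c_{\tau_0i}$.
It is a datum, because $\de_{\tau_0i}=-\theta\al_i$. By (T1) and (T2) it satisfies
(A1)--(A3). For a loop we have $x_i=-y_i$ and $\ka_i(\la)=q_i^{-\la_i}$, so
$\Pi_i(\la)=0$ if and only if $\la_i$ is even. Hence $\Gamma(\DD')=\Gamma_\theta$.

The vector $T_{w_X}(E_k)$ spans the subspace of weight $\de_k$ in
$\operatorname{ad}(U_X)E_k$, \cite{Ko}. Modulo $J$, the operator
$\operatorname{ad}E_j$, $j\in X$, acts on weight vectors as a nonzero multiple of right
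multiplication by $E_j$. So this subspace maps onto $(U^+/J)[\de_k]$, and
$T_{w_X}(E_k)$ is congruent to a nonzero multiple of $Z_k$. For a suitable $c$, the
equations of Proposition \ref{frob} for $\DD'$ therefore say that $f$ is $\mathcal B$
invariant. Since $\omega=1$, the functional $\ep$ is multiplicative. Hence
$a\mapsto(u\mapsto\ep(ua))$ is an isomorphism $A(\DD')\to A_\theta$. Thus $A_\theta$
is spherical, with monoid $\Gamma_\theta$ and datum $(\Xi,1,\tau_0,c,0)$. It is graded
by $\Omega$ in view of (\ref{tails}).

Now let $(\Xi,\omega,\tau,c',s)$ be the datum of $A$. By (T1), $s=0$. We claim that
$\tau$ is a restriction of $\tau_0$. Suppose $\tau i=k\neq\tau_0i$. Since
$\theta\ga_i=-\ga_i$, the vector $\al_i+\al_k$ is fixed by $\tau_0$. So $i\ne k$, and
$\tau_0$ fixes both nodes. If $i\notin I_0$, then $\al_i+\de_k$ and $\al_i+\de_i$ are
both orthogonal to $X$. Hence $\al_i-\al_k\perp X$, contrary to (T3). If $i\in I_0$,
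then $(\ga_i)_i=2+a_{ik}$ is even. The two roots have equal length, so $a_{ik}=0$, and
(A2) gives $\tau k=i$. By (\ref{res}), $\al_i-\al_k$ is then orthogonal to $\Xi$.
This is false, since $2\varpi_i\in\Xi$. The claim is proved.

By (T2) and (A2), the set $I_\tau$ is stable under $\tau_0$. Suppose that some
$i\notin X$ lies outside $I_\tau$. Let $h(\la)$ be the coefficient of $\al_i$ in $\la$.
The form $h$ vanishes on $\Sigma$, and it is nonnegative and not identically zero on
$\Gamma_\theta$. By (\ref{tails}), the sum of the $A_\la$ with $h(\la)>0$ is a
nontrivial invariant ideal. This is excluded, so $I_\tau=I\setminus X$.

Now (\ref{res}) says that $\omega$ factors through $\Omega$, and (\ref{tails}) shows
that $A$ is graded by $\Omega$. Twist $A$ by a 2-cocycle of $\Omega$ with commutator
$\omega^{-1}$. The result lies in a twist of the $\Xi$-graded algebra $\HH$, so it has
no zero divisors. It has the same invariant ideals as $A$. We may therefore assume
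$\omega=1$. Then (A2) gives $c'_i=c'_{\tau_0i}$. The vectors $\ga_i$ for different
orbits of $\tau_0$ are linearly independent, so a character of $\Xi$ takes $c'$ to
$c$. By Theorem \ref{main} c), $A\simeq A_\theta$.
\end{proof}

\end{document}
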